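# UNCONDITIONAL BASIC SEQUENCES OF OPERATORS

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is an infinite-dimensional reflexive Banach space $X$ such that no infinite sequence of operators on $X$ is an unconditional basic sequence in the operator norm.

## §0. Introduction.

Let $X$ be an infinite-dimensional Banach space, and let $L(X)$ be the Banach space of all bounded operators on $X$. A basic sequence $(T_n)$ in $L(X)$, as in any other space, is *unconditional* if changing the signs of the coefficients in a sum $\sum a_nT_n$ alters its norm by at most a fixed factor. Such sequences are usually easy to find. For instance, if $X$ has an unconditional basis, then the diagonal operators form a copy of $\ell_\infty$. This paper is about whether they can always be found.

For $X$ in place of $L(X)$ the question was settled by Gowers and Maurey [GM]. Their space is *hereditarily indecomposable*, or H.I.: given two infinite-dimensional subspaces $Y,Z$ and $\eta>0$, there are $y\in Y$ and $z\in Z$ with $\|y-z\|<\eta\|y+z\|$. No such space has an unconditional basic sequence. This route is closed for $L(X)$. As Argyros and Haydon pointed out (see [AH] and [ADT]), $L(X)$ has a complemented copy of $X^*$ consisting of rank-one operators, and is therefore always decomposable. Their remark leaves the question of whether $L(X)$ must also contain an unconditional basic sequence. We have not traced a first statement of this question, and we know of no previous answer.

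Making $X$ itself H.I. is far from enough, since $\ell_\infty$ embeds in $L(X)$ for a number of H.I. spaces [ABDS]. Argyros, Deliyanni and Tolias [ADT] constructed a space with a basis whose algebra of *diagonal* operators is H.I. On the space of Argyros and Haydon [AH] every operator is a scalar plus a compact operator, but the dual is isomorphic to $\ell_1$, so $L(X)$ contains $\ell_1$. Very recently Wang and Zhu [WZ] obtained a reflexive space with the scalar-plus-compact property. That property reduces the question to the compact operators, but gives no upper estimates for the norm of a sum of finite-rank operators. Such estimates are the main difficulty in proving the following result.

**Theorem 0·1.** *Over either the real or the complex field, there is an infinite-dimensional reflexive Banach space $X$ with a basis such that $L(X)$ contains no unconditional basic sequence.*

The proof needs several known techniques. The coding of special sequences is that of Maurey and Rosenthal [MR] and of [GM], and Lemma 9 uses the $\ell_1$-averages of Schlumprecht [S] and [GM]. Our admissibility condition is a form of saturation under constraints, a method due to Odell and Schlumprecht [OS] and developed by Argyros and Motakis [AM1], [AM2]. To obtain the scalar-plus-compact property we separate $Tx_n$ from the line through $x_n$, as in [AH]. Like [WZ], we do this for arbitrary weakly null sequences, using seminorms whose indices tend to infinity.

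The new part of the argument concerns sequences of operators. We find, in any subspace spanned by successive finite-rank operators, an operator $u$ whose range is detected by essentially one prescribed seminorm. We then code a functional $g$ together with the functional $g\circ u$. A special sequence can detect the image of a vector under a sum of these operators only if its companion sequence detects the vector itself. This bounds the operator norm for one choice of signs, while another choice gives a much larger norm.

In §1 we give a criterion for $L(X)$ to have no unconditional basic sequence. The space is defined in §2, and the first two conditions of the criterion are checked in §3. The third, which is the heart of the matter, occupies §4. Two consequences are recorded in §5. Throughout, $\mathbb K$ is the scalar field and basic sequences are infinite.

## §1. Diagonal sequences.

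Let $X$ have a normalized bimonotone basis $(e_n)$. We use the same letter for an interval $E\subset\mathbb N$ and the corresponding projection, and write $P_a$ for the projection on $[1,a]$. An operator $u$ is *supported in* $E$ if $u=EuE$. The smallest interval supporting a vector, functional or operator is denoted by $\operatorname{ran}$. An object is *beyond* $q$ if it is supported in $(q,\infty)$, and objects are *successive* if they are supported in finite intervals $E_1<E_2<\cdots$.

A *diagonal sequence* is a sequence of successive non-zero operators. Its linear span is a *diagonal subspace* of $L(X)$.

**Theorem 1·1.** *Let $X$ be a reflexive space with a normalized bimonotone basis, and suppose that*

*(i) every operator on $X$ is a scalar plus a compact operator;*

*(ii) neither $X$ nor $X^*$ contains an unconditional basic sequence;*

*(iii) no diagonal sequence is unconditional.*

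*Then $L(X)$ contains no unconditional basic sequence.*

**Proof.** Suppose that $(T_n)$ is one. By (i), after replacing it by suitable combinations of $T_{2n-1}$ and $T_{2n}$, we may assume that each $T_n$ is compact.

Let $\Phi$ be one of the maps $T\mapsto Te_i$ or $T\mapsto T^*e_i^*$. Block bases of $(T_n)$ are unconditional, so by (ii) $\Phi$ is not an isomorphism on any block subspace. Every block subspace therefore has a normalized block basis whose images tend to zero as fast as we like, and hence a further block subspace on which $\Phi$ has arbitrarily small norm. Applying this to $2a$ such maps in turn, we find normalized blocks $S$ of $(T_n)$, arbitrarily far out, with $\|P_aS\|+\|SP_a\|$ arbitrarily small.

Since the basis is shrinking, $P_aSP_a\to S$ for compact $S$. Given $\eta_k>0$, we can thus choose a normalized block basis $(S_k)$ of $(T_n)$ and integers $0=a_0<a_1<\cdots$ with
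$$\|P_{a_{k-1}}S_k\|+\|S_kP_{a_{k-1}}\|+\|S_k-P_{a_k}S_kP_{a_k}\|\le\eta_k .$$
If $E_k=(a_{k-1},a_k]$, then $\|S_k-E_kS_kE_k\|\le\eta_k$. When $\sum\eta_k$ is small, the diagonal sequence $(E_kS_kE_k)$ is equivalent to $(S_k)$, contrary to (iii). $\square$

## §2. The space $X$.

The norm will be the supremum of $\|\cdot\|_\infty$ and a sequence of seminorms $\rho_1,\rho_2,\dots$ on $c_{00}$. We call their indices *levels*. The level $l$ has *class* $r\in\{0,1,2\}$ if $l\equiv r+1 \pmod 3$. Put $d_0=100$ and, for $l\ge1$,
$$p_l=d_{l-1},\qquad \epsilon_l=d_{l-1}^{-1},\qquad \delta_l=d_{l-1}^{-2},\qquad m_l=d_{l-1}^{3},\qquad d_l=d_{l-1}^{\,5p_l}.$$
Then $\delta_ld_l^{1/p_l}=m_l\le d_l$ and $d_{l-1}^{1/p_l}\le2$. Each $d_l$ is even and divisible by $d_{l-1}$, and $\log m_l/\log d_l\to0$.

Next we fix a coding. For each level $j$ of class 1 or 2 and each $q$, partition the functionals supported in $[1,q]$ into countably many sets of $\ell_1$-diameter at most $1/d_j$. Write $[f]$ for the set containing $f$. A *history* is a sequence
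$$H=(j;\ q_1,[f_1],[g_1];\ \dots;\ q_i,[f_i],[g_i]),\qquad i\ge0,$$
where $0=q_0<q_1<\dots<q_i$, and $[f_s],[g_s]$ belong to the partition for $j$ and $q_s$. There are countably many histories. Let $\sigma$ be an injection from them to the levels of class 0 such that $\sigma(H)>\max\{j+1,q_i\}$.

Suppose for the moment that the seminorms are given. Put
$$|x|_q=\|x\|_\infty\vee\sup_{l>q}\rho_l(x),\qquad \|x\|=|x|_0 .$$
For a functional $h$ and a seminorm $\rho$, we write $|h|\le\rho$ if $|h(x)|\le\rho(x)$ for all $x$.

A finite or infinite sequence of functionals $(h_i)$ is *admissible* if there are integers $0=q_0<q_1<\cdots$ such that $h_i$ is supported in $(q_{i-1},q_i]$ and $|h_i|\le|\cdot|_{q_{i-1}}$. We call $(q_{i-1},q_i]$ the *interval of* $h_i$. Since $|\cdot|_q$ decreases with $q$, subsequences of admissible sequences are admissible.

If $j$ has class 1 or 2, a *$j$-chain* is a sequence $(q_i,f_i,g_i)_{i=1}^k$ with $k\le d_j$ and $0=q_0<q_1<\dots<q_k$, such that $f_i,g_i$ are supported in $(q_{i-1},q_i]$ and
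$$|f_i|\le\rho_{t_i},\qquad |g_i|\le\rho_{t_i+1},\qquad\text{where } t_i=\sigma\bigl(j;(q_s,[f_s],[g_s])_{s<i}\bigr).$$
When $j$ has class 1 we also require every $g_i$ to be zero. The $t_i$ are the *labels* of the chain. Both $(f_i)$ and $(g_i)$ are admissible, because $t_i>q_{i-1}$.

If $l$ has class 0, a sequence is *$l$-admissible* if it is admissible and has at most $d_l$ terms. If $l$ has class 1 or 2, the $l$-admissible sequences are the sequences $(f_i)$ and $(g_i)$ that come from $l$-chains. We require that
$$\rho_l(x)=\delta_l\sup\Bigl\{\Bigl(\sum_i|h_i(Ex)|^{p_l}\Bigr)^{1/p_l}:\ (h_i)\text{ is $l$-admissible},\ E\text{ is an interval}\Bigr\}.\tag{1}$$

These equations have a solution. Indeed, the sequences of seminorms dominated by the $\ell_1$-norm form a complete lattice. The right-hand sides of (1) define an order-preserving map of this lattice into itself, and such a map has a fixed point [T]. Fix a solution and let $X$ be the completion of $(c_{00},\|\cdot\|)$. Interval projections are contractive for every $\rho_l$, and $(e_n)$ is a normalized bimonotone basis.

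By Hölder's inequality, an $l$-admissible sequence with exactly $d_l$ terms satisfies
$$\frac{m_l}{d_l}\sum_{i=1}^{d_l}|h_i(x)|\le\rho_l(x).\tag{2}$$
In the lemmas that follow, vectors are finitely supported.

**Lemma 1.** *(a) If $x$ is beyond $q$, then $\rho_l(x)\le\delta_l\|x\|+m_l|x|_q$ for every $l$.*

*(b) If $x$ is the sum of successive vectors $x_1,\dots,x_N$ and $N\le d_{l-1}$, then*
$$\rho_l(x)\le2\max_n\rho_l(x_n)+2N\delta_l\max_n\|x_n\|.$$

*(c) If $x$ is the sum of at most $d_L$ successive vectors of norm at most 1, then $|x|_L\le3$.*

**Proof.** Take $(h_i)$ and $E$ as in (1). For (a), at most one $h_i$ with $q_{i-1}<q$ acts on $Ex$, and its value is at most $\|x\|$ in modulus. The others have values at most $|x|_q$.

For (b), the functionals whose intervals meet just one $\operatorname{ran}x_n$ contribute at most $(\sum_n\rho_l(x_n)^{p_l})^{1/p_l}\le 2\max\rho_l(x_n)$. Each $\operatorname{ran}x_n$ meets at most two of the other intervals, so the other functionals contribute at most $2\delta_l\sum\|x_n\|$. Part (c) follows from (b). $\square$

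We say that $x$ is *$L$-pure* if $\|x\|\le1$ and $\rho_l(x)\le\epsilon_{\min\{l,L\}}$ for every $l\ne L$.

**Lemma 2.** *Let $x$ be beyond $L$, with $|x|_L\le3$. Then $\|x\|\le4m_L$, and $x/B$ is $L$-pure whenever $B\ge\max\{\rho_L(x),3d_{L-1}^2\}$. In particular, $x/(4m_L)$ is $L$-pure.*

**Proof.** For $l\le L$, Lemma 1(a) gives $\rho_l(x)\le\delta_l\|x\|+3m_l$, and the first assertion follows. For $l<L$ we have $3m_l\le3d_{L-1}\le\epsilon_LB$. Hence $\|x\|\le B$, and $\rho_l(x/B)\le\delta_l+\epsilon_L\le\epsilon_l$ for $l<L$. For $l>L$ we have $\rho_l(x/B)\le3/B\le\epsilon_L$. $\square$

**Lemma 3.** *Let $L$ have class 0 and let $\rho_L(z)\le1$. There is a set $S$ of fewer than $d_L$ integers such that $|Jz|_a\le1/m_L$ for every interval $J$ disjoint from $S$, where $a=\min J-1$. If moreover $|z|_{L-1}\le1$, then $\|Jz\|\le1$ for each such $J$.*

**Proof.** Put $q_0=0$. For as long as possible, let $q_i$ be least such that $|(q_{i-1},q_i]z|_{q_{i-1}}>1/m_L$. Norming functionals for these restrictions form an admissible sequence, so by (2) there are fewer than $d_L$ steps. Let $S=\{q_1,q_2,\dots\}$. The first assertion follows from the minimality of the $q_i$. For the second, Lemma 1(a) gives $\rho_l(Jz)\le\delta_l\|Jz\|+m_l/m_L\le\frac12\|Jz\|+\frac12$ when $l<L$. $\square$

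The next lemma shows that admissible sequences are always available.

**Lemma 4.** *Let $x_n,y_n$ be supported in $E_n$, where $E_1<E_2<\cdots$ are finite intervals. Suppose that $(y_n)$ is bounded, that the $x_n$ are all zero or all of norm 1, and that $\inf_n\operatorname{dist}(y_n,\mathbb Kx_n)>0$. Then, after passing to a subsequence, there are $c>0$ and functionals $h_n$ supported in $E_n$ such that*
$$|h_n|\le|\cdot|_{\max E_{n-1}},\qquad h_n(x_n)=0,\qquad h_n(y_n)=c,$$
*where $\max E_0=0$.*

**Proof.** Fix a free ultrafilter $\mathcal U$. For bounded sequences $z=(z_n)$ with $z_n$ supported in $E_n$, define the seminorm $\nu(z)=\inf_q\lim_{\mathcal U}|z_n|_q$. If $\nu(z)=0$, then Lemma 1(a) gives $\lim_{\mathcal U}\rho_l(z_n)\le\delta_1\lim_{\mathcal U}\|z_n\|$ for every $l$. Since $\|z_n\|$ is the maximum of $|z_n|_q,\rho_1(z_n),\dots,\rho_q(z_n)$, it follows that $\lim_{\mathcal U}\|z_n\|=0$.

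Thus $\nu$ is a norm on the span of $x=(x_n)$ and $y=(y_n)$, and $2c=\inf_\lambda\nu(y-\lambda x)$ is positive. Fix $q$. By compactness in this finite-dimensional span, there is a set in $\mathcal U$ of indices $n$ such that $|\alpha y_n+\beta x_n|_q\ge\frac12\nu(\alpha y+\beta x)$ for all scalars $\alpha,\beta$. For these $n$, the Hahn–Banach theorem gives $h$ with $|h|\le|\cdot|_q$, $h(x_n)=0$ and $h(y_n)=c$, and we may restrict $h$ to $E_n$. Now choose the subsequence inductively. $\square$

**Corollary 5.** *The space $X$ is reflexive.*

**Proof.** A sum of $d_L$ successive unit vectors beyond $L$ has norm at most $4m_L$, by Lemmas 1 and 2. Since $m_L/d_L\to0$, the basis is shrinking. If $(y_n)$ is a seminormalized block basis, then Lemma 4 and (2) show that, for each $L$ of class 0, some partial sum of $\sum y_n$ has norm at least $cm_L$. So the basis is boundedly complete. These two properties imply reflexivity, by James's theorem [LT, 1.b.5]. $\square$

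## §3. Operators on $X$.

The injectivity of the coding is used only in the following lemma.

**Lemma 6.** *Let $(q_i,f_i,g_i)_{i=1}^k$ be a $j$-chain with labels $t_i$. For each $i$, let $y_i$ be supported in $(q_{i-1},q_i]$ and be either $t_i$-pure or $(t_i+1)$-pure. Then*
$$\rho_j\Bigl(\sum_iy_i\Bigr)\le1+\delta_j\max\Bigl\{\bigl\|(f_i(y_i))_i\bigr\|_{p_j},\ \bigl\|(g_i(y_i))_i\bigr\|_{p_j}\Bigr\}.$$

**Proof.** Let $(q'_s,f'_s,g'_s)$ be any $j$-chain, with labels $t'_s$, and let $E$ be an interval. We estimate the $\ell_{p_j}$-norm of $(f'_s(E\sum y_i))_s$. The argument for $(g'_s)$ is the same.

If $t'_s\ne t_i$, then these labels differ by at least 3 and both exceed $j+1$. Purity gives $|f'_s(Ey_i)|\le\epsilon_{j+2}\le d_j^{-2}$. All such pairs together contribute at most 1.

If $t'_s=t_i$, then $s=i$ and the two histories agree before $i$. Let $i_0$ be the last index at which this happens. The pair $(i_0,i_0)$ contributes at most 1. For $i<i_0$ we have $[f'_i]=[f_i]$, so $|f'_i(Ey_i)|\le|f_i(Ey_i)|+1/d_j$. Finally, $Ey_i$ is $y_i$ or $0$ for all but two values of $i$. The total is at most $5+\|(f_i(y_i))\|_{p_j}$, and $5\delta_j\le1$. $\square$

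For $j$ of class 1 put $\gamma_j=m_j/(16m_{j-1})$. Note that $\gamma_j\to\infty$.

**Lemma 7.** *Let $(h_n)$ be an infinite admissible sequence with intervals $(a_{n-1},a_n]$. Let $x_n$ be supported in $(a_{n-1},a_n]$, with $\|x_n\|\le1$ and $h_n(x_n)\to0$. Let $j$ have class 1, let $k=d_j$, let $Q\ge j$, and let $N_1,\dots,N_k$ be infinite subsets of $\mathbb N$. There are levels $t_i$ and sets $A_1<\dots<A_k$, with $A_i\subset N_i$, such that if*
$$b_i=a_{\min A_i-1},\qquad q_i=a_{\max A_i},\qquad y_i=\frac1{4m_{t_i}}\sum_{n\in A_i}x_n,\qquad f_i=\frac{m_{t_i}}{d_{t_i}}\sum_{n\in A_i}h_n,$$
$$x=\frac1{4m_{j-1}}\sum_{i=1}^ky_i=\sum_n\alpha_nx_n,\qquad g=\frac{m_j}{k}\sum_{i=1}^kf_i=\sum_n\beta_nh_n,$$
*then the following hold.*

*(i) $|A_i|=d_{t_i}\le b_i$ and $b_i\ge Q$.*

*(ii) $(q_i,f_i,0)_{i=1}^k$ is a $j$-chain with labels $t_i$, and $|g|\le\rho_j$.*

*(iii) $x$ is $(j-1)$-pure.*

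*(iv) $0\le\alpha_n\le1$, and $\sum_{n\in A_i}\alpha_n\beta_n=\gamma_j/k$ for each $i$.*

**Proof.** Having made the first $i-1$ choices, let $t_i$ be the next label. Choose $A_i\subset N_i$ of size $d_{t_i}$, after $A_{i-1}$, and so far out that (i) holds and $|h_n(x_n)|\le1/k$ for $n\in A_i$. By (2), $|f_i|\le\rho_{t_i}$, so the chain continues. Another application of (2) completes (ii).

Each $y_i$ is $t_i$-pure by Lemmas 1(c) and 2, and $|f_i(y_i)|\le1/k$. Lemma 6 gives $\rho_j(\sum y_i)\le2$. Together with Lemma 1(c) this gives $|\sum y_i|_{j-1}\le3$, and (iii) follows from Lemma 2. Part (iv) is immediate. $\square$

A reflexive real space with the following property was first constructed in [WZ].

**Proposition 8.** *Every operator from a closed subspace $Y\subset X$ into $X$ is a multiple of the inclusion plus a compact operator.*

**Proof.** Let $T$ be such an operator and let $(z_n)$ be a normalized weakly null sequence in $Y$. We claim that $Tz_n-\lambda z_n\to0$ along a subsequence, for some $\lambda$. If not, then $\liminf\operatorname{dist}(Tz_n,\mathbb Kz_n)>0$. After passing to a subsequence, we can find $x_n,y_n$ satisfying the hypotheses of Lemma 4, with $\|x_n\|=1$ and
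$$\sum_n\bigl(\|z_n-x_n\|+\|Tz_n-y_n\|\bigr)\le1.$$
Apply Lemma 4 and then Lemma 7. The vector $z=\sum\alpha_nz_n$ has norm at most 2, while $|g(Tz)|\ge c\gamma_j-1$. For large $j$ this is impossible.

Suppose two such sequences $(z_n)$ and $(z'_n)$ give scalars $\lambda$ and $\lambda'$. We may assume that $z_1,z'_1,z_2,z_2',\dots$ are successive, up to errors tending to zero. Applying the claim to their normalized sums, we obtain $\mu$ with $(\lambda-\mu)z_n+(\lambda'-\mu)z'_n\to0$ along a subsequence. Bimonotonicity gives $\lambda=\mu=\lambda'$.

Thus one scalar $\lambda$ works for all sequences, and $T-\lambda$ maps weakly null sequences to norm null sequences. Since $Y$ is reflexive, $T-\lambda$ is compact. $\square$

**Lemma 9.** *For every $q$, every block subspace of $X^*$ contains a finitely supported functional $h$ beyond $q$ with $\|h\|=1/4$ and $|h|\le|\cdot|_q$.*

**Proof.** Choose $L>q$ of class 0 and put $M=2d_L$. We first find in the subspace a norm-one functional $f$ beyond $q$ which is a sum of successive functionals $f_1,\dots,f_M$ of norm at most $2/M$.

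Choose $L'\ge q$ and $s$ with $M^s\le d_{L'}$ and $2^s>4m_{L'}$. Take $M^s$ successive norm-one functionals from the subspace, beyond $L'$. Testing on a sum of norming vectors and using Lemmas 1(c) and 2, we see that their sum has norm at least $M^s/(4m_{L'})$. If no $f$ existed, then grouping the terms $M$ at a time, $s$ times over, would bound that norm by $(M/2)^s$. This is a contradiction.

Now let $|z|_q\le1$. By Lemma 3, $\mathbb N$ is a disjoint union of at most $M$ intervals $J$ with $\|Jz\|\le1$, namely the points of $S$ and the gaps they leave. There are at most $2M$ pairs $(i,J)$ for which $J$ meets $\operatorname{ran}f_i$. So $|f(z)|\le4$, and we take $h=f/4$. $\square$

**Proposition 10.** *Both $X$ and $X^*$ are H.I.*

**Proof.** By the usual perturbation argument it is enough to consider block subspaces. Suppose that $h_1,h'_1,h_2,h'_2,\dots$ is admissible, that $y_1,y'_1,y_2,y'_2,\dots$ are vectors of norm at most 1 supported in the corresponding intervals, and that $h_n(y_n)=h'_n(y'_n)=c>0$. Apply Lemma 7 to the vectors $(y_n-y'_n)/2$ and the functionals $(h_n+h'_n)/2$. Then
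$$x=\tfrac12\sum\alpha_n(y_n-y'_n)\qquad\text{and}\qquad g=\tfrac12\sum\beta_n(h_n+h'_n)$$
have norm at most 1. Testing against these, we see that $\frac12\sum\alpha_n(y_n+y'_n)$ and $\frac12\sum\beta_n(h_n-h'_n)$ have norm at least $c\gamma_j/2$.

By Lemma 4 we can take the $y_n$ and the $y'_n$ from any two given block subspaces of $X$. By Lemma 9 we can instead take the $h_n$ and the $h'_n$ from any two given block subspaces of $X^*$. $\square$

## §4. $L(X)$ contains no unconditional basic sequence.

It remains to deal with diagonal sequences. Our first task is to find, in every diagonal subspace, a sequence to which Lemma 7 can be applied without the sums over the sets $A_i$ becoming large.

For a diagonal sequence $(u_n)$ we put $a_0=0$ and $a_n=\max\operatorname{ran}u_n$. A *short sum* of the sequence is an operator $\sum_{n\in A}u_n$ with $|A|\le a_{\min A-1}$. Short sums of a subsequence are short sums of the original sequence. A *$b$-sum* is a sum of at most $b$ successive contractions, all beyond $b$. Its norm is at most $b$.

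A diagonal sequence of contractions is *witnessed* if there are $c>0$, vectors $x_n$ and functionals $h_n$, supported in $\operatorname{ran}u_n$, such that
$$\|x_n\|\le1,\qquad |h_n|\le|\cdot|_{a_{n-1}},\qquad h_n(x_n)\to0,\qquad h_n(u_nx_n)=c .$$
If we apply Lemma 7 to these witnesses, then $v_i=\sum_{n\in A_i}u_n$ is a short sum and a $b_i$-sum, and
$$g(v_ix)=c\gamma_j/k\qquad(1\le i\le k).\tag{3}$$

**Lemma 11.** *Let $(u_n)$ be a diagonal sequence of contractions with $\inf\|u_n\|>0$. After passing to a subsequence, the sequence $(u_{2n-1}-u_{2n})/2$ is witnessed.*

**Proof.** Choose unit vectors $x_n$ supported in $\operatorname{ran}u_n$ with $\|u_nx_n\|=\|u_n\|$. Lemma 4, applied to the pairs $(0,u_nx_n)$, gives a subsequence and functionals $h_n$ with $|h_n|\le|\cdot|_{a_{n-1}}$ and $h_n(u_nx_n)=c$. We may assume that $h_n(x_n)$ converges. Then $(x_{2n-1}+x_{2n})/2$ and $(h_{2n-1}-h_{2n})/2$ are witnesses, with constant $c/4$. $\square$

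Let $r\in\{0,1,2\}$. An operator $u$ beyond $q$ is *$(q,r)$-fast* if, for every $z$,

(F1) $\|uz\|\le|z|_q$;

(F2) $\rho_l(uz)\le2\delta_l|z|_q$ for all $l\le q$;

(F3) $\rho_l(uz)\le2\delta_{q+1}\|z\|$ for all $l>q$ of class less than $r$.

The last condition is vacuous when $r=0$. The $(q,r)$-fast operators form an absolutely convex set of contractions, and they are $(q',r)$-fast for all $q'\le q$. A diagonal sequence is *$r$-fast* if $\inf\|u_n\|>0$ and each $u_n$ is $(a_{n-1},r)$-fast.

**Lemma 12.** *For each $q$ there is $K(q)\ge2d_q^2$ with the following property. If $v$ is a $b$-sum for some $b$, and $\|v\|\ge K(q)$, then $v/(4\|v\|)$ is $(q,0)$-fast.*

**Proof.** Choose $L>q$ of class 0 and put $K(q)=12d_L^3$. Then $b\ge\|v\|\ge L$. Let $|z|_q\le1$. We may assume that $z$ is beyond $b$, so that $\|z\|\le4m_L$ by Lemma 2. Let $S$ be the set given by Lemma 3.

Fewer than $d_L$ of the summands $u$ of $v$ have $\operatorname{ran}u$ meeting $S$. Their total contribution to $vz$ has norm at most $4d_Lm_L\le\|v\|$. The others fall into at most $d_L$ runs of consecutive summands. The sum of each run has the form $JvJ$ for an interval $J$ disjoint from $S$, and $\|JvJz\|\le\|v\|$ by Lemma 3. Lemma 1(c) now gives $|vz|_L\le4\|v\|$.

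Applied to the individual summands, Lemma 1(c) also gives $|vz|_b\le12m_L$. So, for $l\le L$, Lemma 1(a) gives
$$\rho_l(vz)\le\delta_l\|vz\|+12m_L^2\le\delta_l\bigl(\|vz\|+\|v\|\bigr).$$
It follows that $\|vz\|\le4\|v\|$, and that $\rho_l(vz)\le5\delta_l\|v\|$ for $l\le L$. These give (F1) and (F2). $\square$

**Lemma 13.** *Let $(u_n)$ be $r$-fast, let $v=\sum_{n\in A}u_n$ be a short sum and put $b=a_{\min A-1}$.*

*(a) If $l$ has class 0, $a<l$ and $a\le b$, then $\rho_l(vz)\le8|z|_a+\delta_l\|vz\|$.*

*(b) If $l$ has class at most $r$, then $\rho_l(vz)\le8\|z\|+\delta_l\|vz\|$.*

**Proof.** For $n\in A$ put $E_n=(a_{n-1},a_n]$ and $\theta_n=|E_nz|_{a_{n-1}}$. By (F1), $\|u_nz\|\le\theta_n\le|z|_b$. Since $|A|\le b$, Lemma 1(c) gives
$$\Bigl|\sum_{n\in B}u_nz\Bigr|_b\le3\max_{n\in B}\theta_n\qquad(B\subset A).\tag{4}$$
This proves both parts when $l>b$.

Let $l\le b$, and take $(h_i)$ and $E$ as in (1). At most one $h_i$ with $q_{i-1}<b$ acts on $Evz$, and it contributes at most $\delta_l\|vz\|$. We discard it, so that $q_{i-1}\ge b$ for the functionals that remain.

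Suppose that $l$ has class 0. Norming functionals for the numbers $\theta_n$ form an admissible sequence, so
$$\delta_l\Bigl(\sum_{n\in B}\theta_n^{p_l}\Bigr)^{1/p_l}\le\rho_l(z)\qquad(B\subset A,\ |B|\le d_l).\tag{5}$$
Consider first the $h_i$ whose intervals meet exactly one $E_n$ with $n\in A$. At most $d_l$ values of $n$ arise, and $\rho_l(u_nz)\le2\delta_l\theta_n$ by (F2). Grouping by $n$ and using (5), we see that these functionals contribute at most $2\rho_l(z)$.

If the interval of $h_i$ meets several $E_n$, then (4) gives $|h_i(Evz)|\le3\theta_{n(i)}$ for one of them, $E_{n(i)}$. Each $n$ occurs as $n(i)$ at most twice. By (5) these functionals contribute at most $6\rho_l(z)$. Since $\rho_l(z)\le|z|_a$, this proves (a), and also (b) for class 0.

Finally, suppose that $l$ has class between 1 and $r$. Each remaining $h_i$ is dominated by some $\rho_t$, where $t>b$ and $t$ has class less than $r$. Every $u_n$ with $n\in A$ is $(b,r)$-fast, so $|h_i(Evz)|\le2b\delta_{b+1}\|z\|$ by (F3). The total contribution is at most $2bm_l\delta_{b+1}\|z\|\le(2b/d_b)\|z\|\le\|z\|$. $\square$

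**Lemma 14.** *Every diagonal subspace $Z$ contains a witnessed 0-fast sequence whose short sums are uniformly bounded.*

**Proof.** We first show that $Z$ contains $b$-sums of arbitrarily large norm, $b$ being allowed to vary. Suppose they all have norm at most $C$. By Lemma 11, $Z$ contains a witnessed sequence. Apply Lemma 7 with $Q=k=d_j$. Each $v_i$ has norm at most $C$, so $C^{-1}\sum v_i$ is a $k$-sum. By (3), $c\gamma_j\le\|\sum v_i\|\le C^2$, which is false for large $j$.

Lemma 12 now lets us choose inductively a 0-fast sequence in $Z$, with all its terms of norm $1/4$.

Suppose that $r<2$ and that $Z$ contains an $r$-fast sequence with unbounded short sums. Given $q$, take a short sum $v$ with $\|v\|\ge K(q)$ and put $w=v/(4\|v\|)$. Then $w$ is $(q,0)$-fast. If $l>q$ has class at most $r$, Lemma 13(b) gives
$$\rho_l(wz)\le\bigl(2/\|v\|+\delta_l\bigr)\|z\|\le2\delta_{q+1}\|z\|.$$
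So $w$ is $(q,r+1)$-fast, and it follows that $Z$ contains an $(r+1)$-fast sequence.

The process must stop, because Lemma 13(b) shows that every short sum of a 2-fast sequence satisfies $\|v\|\le8+\delta_1\|v\|$. Hence $Z$ contains a 0-fast sequence with bounded short sums. Apply Lemma 11 to it. The resulting sequence is still 0-fast, and each of its short sums is half the difference of two short sums of the original one. $\square$

We can now produce operators with a prescribed kind of range. It is essential that the constant $\kappa$ below does not depend on $j$.

**Lemma 15.** *Let $Z',Z''$ be diagonal subspaces. There is $\kappa>0$ with the following property. For every $j$ of class 1 and every $Q$, there are $u'\in Z'$, $u''\in Z''$, a vector $x$ and a functional $g$, all supported in a finite interval beyond $Q$, such that $u^\pm=u'\pm u''$ and $f=g\circ u^-$ satisfy*

*(i) $x$ is $(j-1)$-pure, $|g|\le\rho_j$, $g(u^+x)=\kappa$ and $f(x)=0$;*

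*(ii) $|f|\le\rho_{j-1}$;*

*(iii) $u^-z$ is $j$-pure whenever $\|z\|\le1$.*

**Proof.** Apply Lemma 14 to both subspaces and interlace subsequences of the two sequences obtained. Choose each term so late that its predecessor in its own sequence ends after the term last chosen. After scaling down one family of witnessing functionals, we have a witnessed 0-fast sequence $(u_n)$ with odd terms in $Z'$ and even terms in $Z''$. There is $C\ge1$ bounding the norm of every short sum whose indices all have the same parity.

We may assume that $Q\ge j$. Apply Lemma 7, taking $N_i$ to be the integers with the parity of $i$, and keep its notation. The operator $v_i=\sum_{n\in A_i}u_n$ is supported in $D_i=(b_i,q_i]$ and has norm at most $C$. Put
$$B=\frac{18m_j}{m_{j-1}},\qquad u'=\frac1{CB}\sum_{i\text{ odd}}v_i,\qquad u''=\frac1{CB}\sum_{i\text{ even}}v_i .$$
Since $k$ is even, (3) gives (i) with $\kappa=c/(288C)$.

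By (F1), the sequence $(h_n\circ u_n)$ is admissible. So (2) shows that
$$\phi_i=f_i\circ v_i=\frac{m_{t_i}}{d_{t_i}}\sum_{n\in A_i}h_n\circ u_n$$
is dominated by $\rho_{t_i}$. As $t_i>q_{i-1}$, the sequence $(\phi_i)$ is itself admissible. Divide it into groups of $d_{j-1}$ terms and apply (2) at the level $j-1$, which has class 0. This gives $k^{-1}\sum|\phi_i(z)|\le\rho_{j-1}(z)/m_{j-1}$. Since $f=(m_j/CBk)\sum(-1)^{i-1}\phi_i$, we obtain (ii).

For (iii), let $\|z\|\le1$, and put $w_i=(-1)^{i-1}v_iz/C$ and $w=\sum w_i$. Then $\|w_i\|\le1$, $|w|_j\le3$ and $u^-z=w/B$. Also $B\ge3d_{j-1}^2$. By Lemma 2, it is enough to prove that $\rho_j(w)\le B$.

Let $S$ be the set given by Lemma 3 for $z$ and $L=j-1$. Let $w'$ be the sum of those $w_i$ for which $D_i$ misses $S$. Then $\|w-w'\|\le d_{j-1}$ and $|w'|_j\le3$. Take any $j$-chain $(q'_s,f'_s,0)$, with labels $t'_s$, and any interval $E$. Fewer than $d_{j-1}$ of the intervals $I_s=(q'_{s-1},q'_s]$ meet $S$. The corresponding functionals contribute at most $3\delta_jd_{j-1}\le1$ to the expression (1) for $\rho_j(w')$.

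Any other $I_s$ lies in a maximal interval $J$ disjoint from $S$. Put $a=\min J-1$ and $t=t'_s$, so that $a\le q'_{s-1}<t$. If $D_i$ misses $S$ and meets $I_s$, then $D_i\subset J$. Hence $v_iz=v_iJz$ and $a\le b_i$. Lemmas 13(a) and 3 give
$$\rho_t(w_i)\le8|Jz|_a+\delta_t\le8/m_{j-1}+\delta_t .$$
There are at most $d_j$ such indices $i$, and $t>j$. By Lemma 1(b),
$$|f'_s(Ew')|\le16/m_{j-1}+(2+2d_j)\delta_t\le17/m_{j-1}.$$
Adding the contributions, we find that $\rho_j(w)\le d_{j-1}+1+17m_j/m_{j-1}\le B$. $\square$

The last step uses a level of class 2, whose chains contain both $g$ and $g\circ u^-$.

**Theorem 4·1.** *Let $Z',Z''$ be diagonal subspaces of $L(X)$ and let $\eta>0$. There are $U'\in Z'$ and $U''\in Z''$ with $\|U'-U''\|<\eta\|U'+U''\|$.*

**Proof.** Let $\kappa$ be as in Lemma 15, let $j$ have class 2 and put $k=d_j$. We construct a $j$-chain of length $k$. Having chosen its first $i-1$ terms, let $t_i$ be the next label. Apply Lemma 15 at the level $t_i+1$, with $Q=\max\{j,q_{i-1}\}$, to obtain $u'_i,u''_i,x_i,g_i$ and $f_i=g_i\circ u_i^-$. Choose $q_i$ so that they are all supported in $(q_{i-1},q_i]$. Since $|f_i|\le\rho_{t_i}$ and $|g_i|\le\rho_{t_i+1}$, the triple $(q_i,f_i,g_i)$ continues the chain.

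Put $U'=\sum u'_i$, $U''=\sum u''_i$ and $U^\pm=U'\pm U''$.

Let $\|z\|\le1$. The vector $y_i=u_i^-z$ is $(t_i+1)$-pure, so $|f_i(y_i)|\le\epsilon_{t_i}\le1/k$. Moreover $g_i(y_i)=f_i(z)$, and $(f_i)$ is $j$-admissible. Therefore
$$\delta_j\bigl\|(g_i(y_i))_i\bigr\|_{p_j}=\delta_j\bigl\|(f_i(z))_i\bigr\|_{p_j}\le\rho_j(z)\le1 .$$
Lemma 6 gives $\rho_j(U^-z)\le2$. With Lemma 1(c) this gives $|U^-z|_{j-1}\le3$, and Lemma 2 yields
$$\|U^-\|\le4m_{j-1}.$$

Now let $x=\sum x_i$. Each $x_i$ is $t_i$-pure, $f_i(x_i)=0$ and $|g_i(x_i)|\le\epsilon_{t_i}\le1/k$. The same three lemmas give $\|x\|\le4m_{j-1}$. On the other hand, $g_i(U^+x)=\kappa$ for every $i$, so $\rho_j(U^+x)\ge\kappa m_j$. Hence
$$\|U^+\|\ge\frac{\kappa m_j}{4m_{j-1}} .$$
Since $m_j\ge m_{j-1}^3$, the result follows on taking $j$ large. $\square$

Apply this to the spans of the odd and the even terms of a diagonal sequence. It shows that no diagonal sequence is unconditional, which is condition (iii) of Theorem 1·1. The other hypotheses were established in Corollary 5 and Propositions 8 and 10. Theorem 0·1 is therefore proved.

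## §5. Further properties.

Gowers's dichotomy [G] states that every infinite-dimensional Banach space contains either an unconditional basic sequence or an H.I. subspace. Thus $L(X)$, although decomposable, has the following property.

**Corollary 5·1.** *Every closed infinite-dimensional subspace of $L(X)$ contains an H.I. subspace.*

Theorem 4·1 also gives non-commutative counterparts of the H.I. algebra of [ADT].

**Corollary 5·2.** *Let $E_1<E_2<\cdots$ be a partition of $\mathbb N$ into finite intervals. The algebra $\mathcal A$ of all operators on $X$ that commute with every $E_n$ is H.I. In particular, there is an H.I. Banach algebra containing a copy of every matrix algebra.*

**Proof.** By Proposition 8, the compact members of $\mathcal A$ form a hyperplane. Each compact $T\in\mathcal A$ is the norm-convergent sum of the operators $E_nTE_n$. So this hyperplane has a finite-dimensional decomposition whose block subspaces are diagonal subspaces. Theorem 4·1 and the usual perturbation argument show that $\mathcal A$ is H.I. For the last assertion, take $|E_n|=n$. $\square$

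We do not know whether the space of nuclear operators on $X$ contains an unconditional basic sequence.
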